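\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HP}{\mathbb{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ov}{\overline}
\newcommand{\De}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}

\title{Singular values on the boundaries of unbounded Siegel disks}
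\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Siegel disks of entire transcendental maps whose singular values form a bounded set. We prove that an unbounded cycle of Siegel disks with Brjuno rotation number has a singular value on its boundary. It follows that every cycle whose rotation number satisfies Herman's condition, for instance every Diophantine one, has a singular value on its boundary. There is no restriction on the order of the map, on the period, or on the number and position of the singular values. The proof estimates harmonic measure outside the invariant curves.
\end{abstract}

\section{Introduction}

Let $f:\C\to\C$ be an entire transcendental map. Its set of \emph{singular values} $S(f)$ is the closure of the set of its critical and asymptotic values, and $f$ is a covering over $\C\setminus S(f)$. We work in the \emph{Eremenko--Lyubich class}
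\[
\BB=\{f \text{ entire transcendental}: S(f)\text{ is bounded}\},
\]
which contains all entire transcendental maps with finitely many singular values.

An attracting or parabolic cycle has a singular value in its immediate basin. For a cycle of Siegel disks the classical statement is weaker: the boundary lies in the closure of the union of the singular orbits. Benini and Fagella \cite{BF17} sharpened this for maps whose periodic rays exist and land. These rays cut out \emph{basic regions} around the disks, and either one singular orbit is trapped in these regions, or infinitely many singular orbits are trapped there for longer and longer times. They leave open what the second alternative allows when the singular values escape.

The closest relation one can hope for is that a singular value lies on the boundary itself. This depends on the arithmetic of the rotation number $\alpha$. Let $q_n$ be the denominators of its continued fraction approximants. Then $\alpha$ is a \emph{Brjuno number} if
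\[
\sum_{n}\frac{\log q_{n+1}}{q_n}<\infty .
\]
It belongs to \emph{Herman's class} $\HH$ if every analytic circle diffeomorphism with rotation number $\alpha$ is analytically linearizable. Diophantine numbers belong to $\HH$, and all elements of $\HH$ are Brjuno numbers \cite{Yo02}. Herman \cite{He85} proved that a bounded Siegel disk with rotation number in $\HH$ has a critical point on its boundary, provided that the map is injective there. For work on this proviso see \cite{Ro98,GS03,CR16}, and for a priori bounds in the polynomial case see \cite{DL22,DLZ26}.

Transcendental maps add a second difficulty, because their Siegel disks can be unbounded. Herman, Baker and Rippon asked whether an unbounded Siegel disk of $\lambda(e^z-1)$ has the singular value on its boundary. Rempe \cite{Re04}, and independently Buff and Fagella, showed that it does. Rempe \cite{Re08} then proved the same for every unbounded invariant Siegel disk of a map in $\BB$, assuming that \emph{all singular values lie in the Julia set}.

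This assumption excludes the following scenario. The closure of the disk may separate the plane, and a singular value may be hidden in one of the holes, which are Fatou components. The disk may then wind around this value more and more often, so that its preimage, which is the disk itself, reaches infinity. Without the assumption, results are known for maps with two critical values and no asymptotic value \cite{Re08}, for certain bounded disks of maps with two singular values \cite{BF18}, and for special families with rotation numbers of bounded type \cite{Za10,CE18,YZZ26}. Our main theorem rules out the scenario in the whole class $\BB$, for all Brjuno numbers.

\begin{thm}[Unbounded Siegel disks]\label{thm:main}
Let $f\in\BB$, and let $\De_0,\dots,\De_{p-1}$ be a cycle of Siegel disks with Brjuno rotation number. If one of the disks is unbounded, then some $\partial\De_i$ contains a singular value of $f$.

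More precisely, if no $\partial\De_i$ contains a singular value, then every $\De_i$ is bounded and $f$ is univalent in a neighbourhood of its closure.
\end{thm}

The last conclusion is exactly what Herman's theorem forbids, so we obtain a statement with no hypothesis other than the arithmetic one.

\begin{thm}[Singular values on the boundary]\label{thm:herman}
Let $f\in\BB$. Every cycle of Siegel disks of $f$ with rotation number in $\HH$ has a singular value of $f$ on the boundary of one of its disks.
\end{thm}

Some arithmetic condition is needed in Theorem~\ref{thm:herman}. The family $\lambda(e^z-1)$ contains maps with bounded Siegel disks \cite{ABC04}, and the closure of such a disk cannot contain the omitted value. We do not know whether the Brjuno condition is needed in Theorem~\ref{thm:main}; Rempe's theorem does not require it. We also do not decide whether the singular value found is critical or asymptotic, and we make no claim outside $\BB$.

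Theorem~\ref{thm:herman} gives information in the situation left open in \cite{BF17}. Let $\widehat\BB$ be the class of finite compositions of finite order maps in $\BB$, for which dynamic rays exist by \cite{RRRS}.

\begin{cor}[One singular orbit for each cycle]\label{cor:FS}
Let $f\in\widehat\BB$ be a map whose periodic rays land. Suppose that no singular orbit meets a periodic ray or a periodic point in the Julia set. Then each cycle of Siegel disks with rotation number in $\HH$ has a singular orbit which lies on its boundary, stays in its basic regions, and does not meet the boundary of any other cycle of Siegel disks.

In particular, if all but $q$ singular values escape or lie in the Fatou set, then at most $q$ of these cycles are bounded.
\end{cor}

To prove Theorem~\ref{thm:main} we exhaust the disks by invariant curves. We measure how well the singular values are hidden by their \emph{depth} $Y$, the largest hyperbolic distance from $\infty$ to a singular value in the exterior of such a curve. There are three estimates.
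\begin{enumerate}
\item The infinite degree of $f$ causes losses of size only $O(\sqrt Y)$. This is a length--area argument.
\item The logarithmic energy of the invariant measure on the curve, seen from outside, is $o(Y)$. This is the only use of the Brjuno condition.
\item A periodic point cannot be hidden deeper than this energy, because the rotation would carry the arc that hides it to a disjoint arc that hides it too. A singular value off the boundary behaves like a periodic point.
\end{enumerate}
Together they give $Y=o(Y)$, so $Y$ stays bounded.

The use of induced circle maps goes back to Ghys and Herman, and the idea of seeking bounds uniform along the exhaustion to Shishikura (see \cite{Za10}). The second estimate uses the cross-ratio technique of \'Swi\k{a}tek \cite{Sw98} and the easy half of Yoccoz's lemma on almost parabolic maps (see \cite{dFdM99}). Lemma~\ref{lem:return} adapts a hyperbolic area argument of Ye, in the form given in \cite{PRW26}; see also \cite{DPU26}.

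Section~\ref{sect:background} collects the known facts that we use. Section~\ref{sect:proof} proves the three estimates, and then the two theorems and the corollary.

\section{Background}\label{sect:background}

We write $\D$ for the unit disk and $B(z,t)$ for the Euclidean disk of centre $z$ and radius $t$. The length of an arc $I\subset\T=\R/\Z$ is $|I|$, and $\|x\|=\dist(x,\Z)$. Hyperbolic metrics have curvature $-1$.

Put $\ell_n=\|q_n\alpha\|$. The $q_n$ grow at least exponentially, and for $n\ge1$
\begin{equation}\label{eq:cf}
\frac1{2q_{n+1}}<\ell_n<\frac1{q_{n+1}},\qquad \|j\alpha\|\ge \ell_n\quad\text{for }0<j<q_{n+1}.
\end{equation}

Let $f\in\BB$ and $S(f)\subset B(0,t)$. Each component of $\{|f|>t\}$ is called a \emph{tract}, and a branch of $\log f$ maps it conformally onto the half-plane $\{\operatorname{Re}\zeta>\log t\}$. All Fatou components of $f$ are simply connected \cite{EL92}. As for every entire transcendental map, repelling periodic points are dense in the Julia set.

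The \emph{width} of a family of curves is the reciprocal of its extremal length. For a compact subset $X$ of a domain $\Omega$, we write $\WW(X,\Omega)$ for the width of the curves joining $X$ to $\partial\Omega$. The following facts are standard \cite{Ah73,Po92}.

\begin{lem}[Conformal estimates]\label{lem:std}
Let $\Omega\subset\Ch$ be a simply connected hyperbolic domain.
\begin{enumerate}
\item[\rm(a)] If $X\subset\Omega$ is a continuum, then $\diam_\Omega X\le C\,\WW(X,\Omega)$. If $X$ lies within hyperbolic distance $1$ of a union of $k$ geodesic segments of length at most $d$, then $\WW(X,\Omega)\le Ck(1+d)$. Here $C$ is absolute.
\item[\rm(b)] Suppose that $\infty\in\Omega$. Let $G$ be the Green function with pole at $\infty$, and let $d=\dist_\Omega(z,\infty)$. Then $G(z)\ge 2e^{-d}$, and $G(z)\le 3e^{-d}$ if $d\ge1$.
\item[\rm(c)] \emph{(Koebe's lemma.)} If $\varphi:\D\to\C$ is univalent and $s>0$, then the diameter of $\{\varphi(re^{2\pi i\theta}):\theta\in I\}$ has a positive lower bound over all $r\in[\frac12,1)$ and all arcs $I$ with $|I|\ge s$.
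\end{enumerate}
\end{lem}

We use Herman's theorem in the following form; compare \cite[\S1]{Re08}.

\begin{thm}[Herman \cite{He85}, Yoccoz \cite{Yo02}]\label{thm:H}
Let $\De$ be a bounded invariant Siegel disk of a nonlinear entire map $g$, with rotation number in $\HH$. Then $g$ is not univalent in any neighbourhood of $\ov\De$.
\end{thm}

The last result is needed only for Corollary~\ref{cor:FS}.

\begin{thm}[Separation Theorem \cite{BF15}]\label{thm:sep}
Let $f\in\widehat\BB$ be a map whose periodic rays land, and let $P\ge1$. The rays fixed by $f^P$ which land together, with their landing points, cut the plane into finitely many basic regions. Distinct Siegel disks invariant under $f^P$ lie in distinct basic regions.
\end{thm}

\section{Singular Values and Invariant Curves}\label{sect:proof}

Let $f\in\BB$ have a cycle of Siegel disks $\De_i$, $i\in\Z$, with $\De_{i+p}=\De_i$ and rotation number $\alpha$. Until the end of the proof of Theorem~\ref{thm:main} we assume that
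\[
S(f)\cap\partial\De_i=\emptyset\qquad\text{for all }i.
\]
Choose conformal maps $\varphi_i:\D\to\De_i$ with $\varphi_{i+1}=f\circ\varphi_i$ and $\varphi_{i+p}(w)=\varphi_i(e^{2\pi \mathrm{i}\alpha}w)$. For $0<r<1$ and an arc $I\subset\T$ put
\[
D_i=\varphi_i(r\ov\D),\qquad \Omega_i=\Ch\setminus D_i,\qquad \Gamma_i=\partial D_i,\qquad
\Gamma_i[I]=\{\varphi_i(re^{2\pi \mathrm{i}\theta}):\theta\in I\}.
\]
Thus $f(\Gamma_i[I])=\Gamma_{i+1}[I]$ and $\Gamma_{i+p}[I]=\Gamma_i[I+\alpha]$.

Let $G_i=G_i^{\T}$ be the Green function of $\Omega_i$. For a closed proper arc $I$, let $G_i^I$ be that of $\Ch\setminus\Gamma_i[I]$. Both have their pole at $\infty$ and are extended by zero. Let $\nu_i(I)$ be the harmonic measure of $\Gamma_i[I]$ in $\Omega_i$, seen from $\infty$, and put
\[
L(s)=\max_i\max_{|I|=s}\,\log\frac1{\nu_i(I)},\qquad E=1+\int_0^{1/2}L(s)\,ds .
\]
Since $L$ is decreasing, $L(s)\le E/s$ for $s\le\frac12$.

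The sets $S(f)\cap\De_i$ and $S_i=S(f)\setminus\De_i$ are compact. So we can fix $\delta\in(0,1)$ and $r_0\in(\frac12,1)$ such that, for all $i$ and all $r\ge r_0$,
\[
S(f)\cap\De_i\subset D_i,\qquad \dist(S(f),\Gamma_i)\ge10\delta,\qquad \dist(S_i,\ov{\De_i})\ge10\delta .
\]
Fix finite sets $V_i=V_{i+p}\subset S_i$ such that the disks $B(v,\delta)$, $v\in V_i$, cover $S_i$.

From now on $r\ge r_0$, and we may increase $r_0$ finitely many times. Constants $C,c>0$, and those implicit in $\lesssim$, may depend on $f$ and on the cycle but \emph{never on $r$}. Subscripts indicate dependence on further parameters.

\begin{lem}[The inverse branch]\label{lem:branch}
Let $O\subset\C$ be a simply connected domain which contains $D_i$ and is disjoint from $S_i$. Then the inverse of $f:D_{i-1}\to D_i$ extends to a univalent map $\psi:O\to\C$.
\end{lem}

\begin{proof}
The map $f$ is a covering over the annulus $O\setminus D_i$. The component of the preimage adjacent to $\Gamma_{i-1}$ contains a closed curve which is mapped homeomorphically onto a curve parallel to $\Gamma_i$. So this component is mapped with degree one.
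\end{proof}

Taking $O=\C$ shows that $S_i\neq\emptyset$.

\begin{defn}[Depth]
The \emph{depth} of the singular values is
\[
Y=Y(r)=1+\max_i\max_{v\in V_i}\dist_{\Omega_i}(v,\infty).
\]
\end{defn}

Let $K_i\subset\Omega_i$ be the union, over $v\in V_i$, of the closed disks $\ov{B(v,\delta)}$ and the geodesic segments of $\Omega_i$ from $v$ to $\infty$. It is a continuum containing $S_i$ and $\infty$, and it lies within hyperbolic distance $Y$ of $\infty$. By Lemma~\ref{lem:std}(a),
\begin{equation}\label{eq:K}
\WW(K_i,\Omega_i)\lesssim Y .
\end{equation}
Our aim is the following bound.

\begin{prop}[Bounded depth]\label{prop:depth}
If $\alpha$ is a Brjuno number, then $Y(r)$ stays bounded as $r\to1$.
\end{prop}

We begin by controlling the part of the plane near infinity. Fix $R_0>e$ with $S(f)\subset B(0,\sqrt{R_0})$. Let $R=R(r)$ be the larger of $R_0+1$ and $\max_i\max_{z\in D_i}|z|$.

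\begin{lem}[Tracts are shallow]\label{lem:tracts}
We have $\log\log R\lesssim\sqrt Y$. Moreover, if $|f(z)|\ge R^2$, then $\dist_{\Omega_i}(z,\infty)\lesssim\sqrt Y$ for all $i$.
\end{lem}

\begin{proof}
Consider the metric
\[
\rho=\frac{|dw|}{(e+|w|)\log(e+|w|)} .
\]
It has finite area, and the $\rho$-distance from $0$ to $w$ is $\log\log(e+|w|)$. For $z\in\Gamma_i$ put $w=f(z)$, and let $\chi_z:\D\to\C$ be the univalent map with $\chi_z(0)=z$ and
\[
f(\chi_z(t))=
\begin{cases}
w+\delta t&\text{if }|w|\le R_0,\\
w\exp\big(\tfrac t2\log|w|\big)&\text{if }|w|>R_0 .
\end{cases}
\]
It exists in the first case because $B(w,\delta)$ contains no singular value, and in the second by the description of the tracts. On $\chi_z(\D)$ we have $|f|<R^2$. The density of $(f\circ\chi_z)^*\rho$ lies between $1/\kappa$ and $\kappa$, for a constant $\kappa>1$.

Put $\eta=1/(4\kappa^2)$. Measuring distances in $f^*\rho$, we see that if $\chi_z(\eta\D)$ meets $\chi_{z'}(\eta\D)$, then $z\in\chi_{z'}(\frac12\D)$. Choose a maximal family $\chi_1,\dots,\chi_N$ of these maps for which the sets $\chi_j(\eta\D)$ are disjoint. Then the sets $\chi_j(\frac12\D)$ cover $\Gamma_i$. We claim that
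\begin{equation}\label{eq:N}
N\lesssim\sqrt Y .
\end{equation}

We may assume that $N\ge2$. Let $O$ be the component of $\Ch\setminus K_{i+1}$ containing $D_{i+1}$. It is simply connected, so Lemma~\ref{lem:branch} gives a domain $U=\psi(O)\supset D_i$ which $f$ maps conformally onto $O$. Let $a_j$ be the Euclidean area of $\chi_j^{-1}(U)\cap\eta\D$. Since $f$ is injective on $U$ and $\rho$ has finite area, $\sum_j a_j\lesssim1$. In particular only boundedly many $j$ have $a_j>\pi\eta^2/4$. Let $\mathcal J$ be the set of the other indices.

Let $j\in\mathcal J$. For a set of $t\in(\eta/2,\eta)$ of measure at least $\eta/4$, the curve $\chi_j(t\,\partial\D)$ is not contained in $U$. This curve meets $\Gamma_i$, because $\Gamma_i$ is connected and contains both $\chi_j(0)$ and a point outside $\chi_j(\eta\D)$. Hence it contains an arc in $U\setminus D_i$ joining $\Gamma_i$ to $\partial U$. If $l_j(t)$ is the length of $\chi_j^{-1}(U)\cap t\,\partial\D$, the family of these arcs has width at least
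\[
\int\frac{dt}{l_j(t)}\ge\frac{(\eta/4)^2}{a_j},
\]
where the integral is over the set of $t$ above and we have used the Cauchy--Schwarz inequality. The families for different $j$ lie in disjoint subsets of $U$, and $f$ maps them to curves joining $\Gamma_{i+1}$ to $K_{i+1}$. So $\sum_{\mathcal J}1/a_j\lesssim Y$ by \eqref{eq:K}. Therefore
\[
(\#\mathcal J)^2\le\sum_{\mathcal J}a_j\sum_{\mathcal J}\frac1{a_j}\lesssim Y,
\]
which proves \eqref{eq:N}.

The connected set $\Gamma_{i+1}$ is covered by $N$ sets of bounded $\rho$-diameter. It also meets a fixed segment joining the centre of $\De_{i+1}$ to a point outside $\De_{i+1}$. This gives $\log\log R\lesssim N\lesssim\sqrt Y$.

Finally let $|f(z)|\ge R^2$. Lifting the radial ray from $f(z)$ to $\infty$, we get a continuum $X\subset\Omega_i$ joining $z$ to $\infty$ on which $|f|\ge R^2$. Every curve from $\Gamma_i$ to $X$ crosses one of the $N$ annuli $\chi_j(\D\setminus\frac12\ov\D)$. So $\WW(X,\Omega_i)\lesssim N$, and Lemma~\ref{lem:std}(a) finishes the proof.
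\end{proof}

For a polynomial of degree $d$, the next inequality would hold with the constant $d$ on the right. The point is that in class $\BB$ the constant is subexponential in $Y$.

\begin{lem}[A Bernstein--Walsh inequality]\label{lem:BW}
Let $s>0$, and let $I$ be a closed arc with $|I|\ge s$, possibly all of $\T$. Then for all $i$ and all $z\in\C$,
\[
G^I_{i+1}(f(z))\le e^{C_s\sqrt Y}\,\log(e+|f(z)|)\,G^I_i(z).
\]
Moreover $L(s)\le C_s\sqrt Y$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:std}(c), the logarithmic capacity of $\Gamma_{i+1}[I]$ is at least $c_s$. Writing the Green function as a potential and using Lemma~\ref{lem:tracts}, we get
\[
G^I_{i+1}(w)\le\log(R+|w|)+C_s\le e^{C_s\sqrt Y}\log(e+|w|).
\]
If $|f(z)|\ge R^2$, then $G_i^I(z)\ge G_i(z)\ge e^{-C\sqrt Y}$ by Lemmas~\ref{lem:tracts} and~\ref{lem:std}(b), and the inequality follows.

On $\{|f|\le R^2\}$ the function $G^I_{i+1}\circ f$ is at most $e^{C_s\sqrt Y}$. It is subharmonic and vanishes wherever $G_i^I$ does. Elsewhere $G^I_i$ is positive and harmonic, and it is at least $e^{-C\sqrt Y}$ on $\{|f|=R^2\}$. So the maximum principle gives the inequality on $\{|f|<R^2\}$. The boundary point $\infty$ is negligible because $G^I_{i+1}\circ f$ is bounded on this set.

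Now take $I=\T$ and compare normal derivatives on $\Gamma_i$. This gives $\nu_{i+1}(J)\le e^{C\sqrt Y}\nu_i(J)$ for every arc $J$, hence $\nu_i(J+\alpha)\le e^{pC\sqrt Y}\nu_i(J)$. If $|J|=s$, then the arcs $J+j\alpha$, $0\le j\le k$, cover $\T$ for some $k$ depending only on $s$ and $\alpha$. The bound on $L(s)$ follows.
\end{proof}

The constant $C_s$ grows too fast as $s\to0$ to be useful for short arcs. For these we use a different estimate, which is linear in $Y$ but much better in $s$.

\begin{lem}[Harmonic measure of short arcs]\label{lem:short}
For all $n\ge1$ we have $L(\ell_n)\le CnY+2\log(1/\ell_n)$.
\end{lem}

\begin{proof}
\textbf{The circle maps.} Let $\HP$ be the lower half-plane. Let $\pi_i=\pi_{i+p}:\HP\to\Omega_i\setminus\{\infty\}$ be a covering map of period $1$ with $G_i\circ\pi_i=2\pi|\im z|$. It extends analytically to $\R$. Choose increasing homeomorphisms $h_i$ of $\R$ with
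\[
\pi_i(h_i(\theta))=\varphi_i(re^{2\pi\mathrm{i}\theta}),\qquad h_{i+p}(\theta)=h_i(\theta+\alpha).
\]
Then $\nu_i(I)=|h_i(I)|$, and $g_i=h_{i-1}\circ h_i^{-1}$ is a lift of the inverse of $f:\Gamma_{i-1}\to\Gamma_i$.

By Lemma~\ref{lem:std}(b), the set $Z_i=\pi_i^{-1}(S_i)$ avoids the strip $|\im z|<e^{-Y}/\pi$. By Lemma~\ref{lem:branch} and reflection, $g_i$ extends univalently to this strip. So Koebe's theorem gives
\begin{equation}\label{eq:nonlin}
|g_i''/g_i'|\lesssim e^Y\qquad\text{on }\R .
\end{equation}

For an interval $X=(a,b)$ with $|X|\le1$, put
\[
\beta_X(x)=\frac1{x-a}+\frac1{b-x}\ge\frac4{|X|},\qquad \omega_i(X)=\sup_{z\in Z_i}\omega_{\HP}(z,X),
\]
where $\omega_\Omega$ denotes harmonic measure in $\Omega$. Up to a constant factor, $\beta_X$ is the hyperbolic density of $\C\setminus(\R\setminus X)$ along $X$. Since $Z_i$ avoids the strip, $1-\omega_i(X)\ge ce^{-Y}$. By Harnack's inequality in the disks $B(v,10\delta)$,
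\begin{equation}\label{eq:omega}
\omega_i(X)\lesssim\sum_{v\in V_i}\omega_{\Omega_i}(v,\pi_i(X)).
\end{equation}

The set $\{z\in\HP:\omega_{\HP}(z,X)>\omega_i(X)\}$ is simply connected and avoids $Z_i$. Since $f^{-1}(\Omega_i)\subset\Omega_{i-1}$, the map $g_i$ continues to it with values in $\HP$. By reflection it continues to the lens formed by this set, its mirror image and $X$. In the same normalization, the hyperbolic density of the lens along $X$ is $\beta_X/(1-\omega_i(X))$. So the Schwarz lemma gives, for $x\in X$,
\begin{equation}\label{eq:schwarz}
\beta_{g_i(X)}(g_i(x))\,g_i'(x)\le\frac{\beta_X(x)}{1-\omega_i(X)}\le e^{CY\omega_i(X)}\beta_X(x).
\end{equation}

\textbf{The return map.} Put $m_n=e^{-L(\ell_n)}$. Let $n\ge2$, and choose $i$ for which $m_n$ is attained on $\Gamma_i$. Let
\[
T_k=h_{i-k}\circ h_i^{-1}=g_{i-k+1}\circ\dots\circ g_i .
\]
After adding an integer, $T_{pq_n}$ becomes a map $T$ with $T(h_i(\theta))=h_i(\theta\pm\ell_n)$, for a fixed choice of sign.

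Given $x=h_i(\theta)$, let $J=(\theta-\ell_{n-1},\theta+\ell_{n-1})$ and $X_k=h_{i-k}(J)$. By \eqref{eq:cf}, the arcs $\Gamma_{i-k}[J]$, $0\le k<pq_n$, cover each point of each of the $p$ curves at most twice. With \eqref{eq:omega} this gives
\[
\sum_{k<pq_n}|X_k|\le2p,\qquad\sum_{k<pq_n}\omega_{i-k}(X_k)\lesssim1 .
\]
Since $\beta_{X_0}(x)\le2/m_{n-1}$, iterating \eqref{eq:schwarz} yields $T_k'(x)\le e^{CY}|X_k|/m_{n-1}$ for $k<pq_n$. By the chain rule and \eqref{eq:nonlin},
\[
|T''/T'|\le M:=e^{C'Y}/m_{n-1}\qquad\text{on all of }\R .
\]

\textbf{The smallest step.} The function $|T(x)-x|$ attains its minimum $m_n$ at some point $x_0$, and $T'(x_0)=1$. Suppose that $m_n<1/M$, and put $t=\sqrt{m_n/M}$. Then $t\le1/M\le m_{n-1}$. For $|x-x_0|\le t$ we have $|T''(x)|\le eM$, and so $|T(x)-x|\le3m_n$. On the other hand, after $\lceil\ell_{n-1}/\ell_n\rceil$ iterations of $T$ the point $x_0$ has moved by at least $m_{n-1}\ge t$. Hence $t\le6m_n\ell_{n-1}/\ell_n$, that is,
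\[
m_n\ge\frac1{36M}\Big(\frac{\ell_n}{\ell_{n-1}}\Big)^2 .
\]
This inequality is trivially true when $m_n\ge1/M$. So in all cases
\[
L(\ell_n)\le L(\ell_{n-1})+CY+2\log(\ell_{n-1}/\ell_n).
\]
Since $L(\ell_1)\lesssim Y$ by Lemma~\ref{lem:BW}, the claim follows by induction.
\end{proof}

\begin{lem}[The energy is small]\label{lem:energy}
Suppose that $\alpha$ is a Brjuno number. Then for every $\eps>0$ we have $E\le\eps Y+C_\eps\sqrt Y$.
\end{lem}

\begin{proof}
For $N\ge2$, Lemma~\ref{lem:short} and \eqref{eq:cf} give
\[
\int_0^{\ell_{N-1}}L(s)\,ds\le\sum_{n\ge N}\ell_{n-1}L(\ell_n)\le CY\sum_{n\ge N}\frac n{q_n}+2\sum_{n\ge N}\frac{\log(2q_{n+1})}{q_n}.
\]
The last sum is finite. Choose $N$ so that the first term on the right is at most $\eps Y$. The rest of the integral is at most $L(\ell_{N-1})\le C_N\sqrt Y$, by Lemma~\ref{lem:BW}.
\end{proof}

An arc $\Gamma_i[I]$ hides a point $x$ from infinity when $G_i^I(x)$ is very small. The energy limits how well two separated arcs can hide the same point.

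\begin{lem}[Two arcs cannot hide one point]\label{lem:two}
Let $I_0,I_1\subset\T$ be closed arcs of length $s$, at distance at least $s$ from each other. Then for all $i$ and all $x\in\C$,
\[
\max\big(G_i^{I_0}(x),\,G_i^{I_1}(x)\big)\ge e^{-C_sE}.
\]
\end{lem}

\begin{proof}
Put $P_0=\Gamma_i[I_0]$ and $P_1=\Gamma_i[I_1]$. Take a function $u$ on $\T$ with $|u'|\le1/s$ which equals $0$ on $I_0$ and $1$ on $I_1$. Regard it as a function on $\Gamma_i$ and extend it harmonically to both sides. The Dirichlet integral over $D_i$ is at most $C_s$. By a Fourier series computation, the Dirichlet integral over $\Omega_i$ equals
\[
\frac1\pi\iint_{\T^2}\log\frac{2}{|e^{2\pi\mathrm{i}h_i(\theta)}-e^{2\pi\mathrm{i}h_i(\theta')}|}\;u'(\theta)u'(\theta')\,d\theta\,d\theta' ,
\]
with $h_i$ as in the proof of Lemma~\ref{lem:short}. The kernel lies between $0$ and $L(\|\theta-\theta'\|)$, so this integral is at most $C_sE$. Hence the annulus $\Ch\setminus(P_0\cup P_1)$ has modulus at least $1/(C_sE)$.

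Let $w$ be the continuous function on $\Ch$ which is harmonic in this annulus and equals $0$ on $P_0$ and $1$ on $P_1$. By symmetry we may assume that $w(x)\ge\frac12$. The continuum $X=\{w\ge\frac12\}$ is separated from $P_0$ by half of the annulus. By Lemma~\ref{lem:std}(a), its hyperbolic diameter in $\Ch\setminus P_0$ is at most $C_sE$.

There is a point $b\in\Omega_i$ with $\omega_{\Omega_i}(b,P_1)\ge\frac12$ and $\dist_{\Omega_i}(b,\infty)\le C+L(s)$. Since $w\ge\omega_{\Omega_i}(\cdot,P_1)$ on $\Omega_i$, we have $b\in X$. As $\Omega_i\subset\Ch\setminus P_0$ and $L(s)\le E/s$, the distance from $x$ to $\infty$ in $\Ch\setminus P_0$ is at most $C_sE$. Now apply Lemma~\ref{lem:std}(b).
\end{proof}

To apply this to a singular value we carry it to a point that returns to itself. Consider pairs $(z,j)\in\C\times\Z$, and allow two kinds of \emph{moves}:
\begin{itemize}
\item from $(z,j)$ to $(f(z),j+1)$;
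\item from $(z,j)$ to $(z',j)$, if $z$ and $z'$ lie in the same component of $\C\setminus\partial\De_j$.
\end{itemize}
Suppose that $(z',j')$ can be reached from $(z,j)$ in finitely many moves. Then for all $r$ close to $1$ and all closed proper arcs $I$ with $|I|\ge s$,
\begin{equation}\label{eq:moves}
G^I_{j}(z)\ge e^{-C\sqrt Y}\,G^I_{j'}(z'),
\end{equation}
where $C$ depends on $s$ and on the moves. For moves of the first kind this is Lemma~\ref{lem:BW}. For the second kind it is Harnack's inequality, since a fixed path from $z$ to $z'$ in $\C\setminus\partial\De_j$ has a fixed neighbourhood which is disjoint from $\Gamma_j$ for $r$ close to $1$.

\begin{lem}[Singular values return]\label{lem:return}
Let $v\in V_i$. There are a pair $(x,j)$ and an integer $m\ge1$ such that $(x,j)$ can be reached from $(v,i)$, and $(x,j+mp)$ can be reached from $(x,j)$.
\end{lem}

\begin{proof}
Let $U_k$ be the component of $\C\setminus\partial\De_{i+k}$ containing $f^k(v)$, as long as this is defined. If $U_k$ meets the Julia set, it contains a periodic point $x$, and we are done. Otherwise $U_k$ is a Fatou component, since its boundary lies in the Julia set, and then $U_{k+1}$ is defined.

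So we may assume that all $U_k$ are Fatou components. If $U_{k+m}=U_k$ for some $k\ge0$ and $m\ge1$, then $U_{k+mp}=U_k$ and we can take $(x,j)=(f^k(v),i+k)$. It remains to show that the $U_k$ cannot be pairwise distinct.

Suppose that they are. Then none of them is a disk of the cycle. There is $k_0$ such that, for $k\ge k_0$, the set $U_k$ is disjoint from the finitely many disks $B(v',10\delta)$, $v'\in V_{i+k}$. For these $k$ it contains no singular value. Since Fatou components are simply connected, $f:U_k\to U_{k+1}$ is then a conformal isomorphism.

Let $\lambda_j$ and $\lambda_j'$ be the hyperbolic densities of $\C\setminus D_j$ and of $\C\setminus(D_j\cup S_j)$. By the Schwarz lemma, $\lambda_j\le|f'|\cdot\lambda'_{j+1}\circ f$ wherever the right side is defined. Hence the areas $A_k=\int_{U_k}\lambda_{i+k}^2$ satisfy
\begin{equation}\label{eq:areas}
A_k\le A_{k+1}+\int_{U_{k+1}}\big((\lambda'_{i+k+1})^2-\lambda_{i+k+1}^2\big),\qquad k\ge k_0 .
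\end{equation}
For fixed $r$ the set $\C\setminus\De_j$ has finite $\lambda_j$-area, so $A_k\to0$.

The function $u=\log(\lambda_j'/\lambda_j)\ge0$ has Laplacian $(\lambda_j')^2-\lambda_j^2\ge0$, and it tends to $0$ at $\Gamma_j$ and at $\infty$. Extended by zero, it is therefore subharmonic on $\Ch\setminus S_j$. Fix a smooth function $\chi\ge0$ on $\Ch$ which vanishes on the disks $B(v',2\delta)$, $v'\in V_j$, and equals $1$ outside the disks $B(v',3\delta)$. On the support of $\nabla\chi$ we have $\lambda'_j\le2/\delta$ and $\lambda_j\ge c$. So
\[
\int_{\C\setminus(D_j\cup S_j)}\chi\,\big((\lambda_j')^2-\lambda_j^2\big)\le\int u\,\nabla^2\chi\lesssim1 .
\]
Summing \eqref{eq:areas} over $k\ge k_0$, we get $A_{k_0}\lesssim1$ uniformly in $r$. But as $r\to1$, the density $\lambda_{i+k_0}$ increases on $U_{k_0}$ to the hyperbolic density of $U_{k_0}$, which has infinite area. This is a contradiction.
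\end{proof}

We can now put the three estimates together.

\begin{proof}[Proof of Proposition~\ref{prop:depth}]
Apply Lemma~\ref{lem:return} to each $v\in V_i$, $0\le i<p$. Fix $s>0$ such that $2s\le\|m\alpha\|$ for each of the finitely many integers $m$ obtained. From now on constants may depend on these choices.

Let $v\in V_i$, with its pair $(x,j)$ and integer $m$, and let $I$ be any closed arc of length $s$. Since $G^I_{j+mp}=G_j^{I+m\alpha}$, inequality \eqref{eq:moves} and Lemma~\ref{lem:two} give
\[
G_i^I(v)\ge e^{-C\sqrt Y}\max\big(G_j^I(x),\,G_j^{I+m\alpha}(x)\big)\ge e^{-C(E+\sqrt Y)} .
\]
Let $\sigma$ be the geodesic segment from $v$ to $\infty$ in $\Ch\setminus\Gamma_i[I]$. By Lemma~\ref{lem:std}(b) and (a),
\begin{equation}\label{eq:upper}
\WW(\sigma,\Ch\setminus\Gamma_i[I])\lesssim E+\sqrt Y .
\end{equation}

Put $d=\dist_{\Omega_i}(v,\infty)$, and suppose that $d\ge1$. In the coordinates of Lemma~\ref{lem:short}, write $v=\pi_i(x_0-\mathrm{i}y_0)$. Then $y_0\le e^{-d}$ by Lemma~\ref{lem:std}(b). Choose for $I$ the arc of length $s$ centred at $h_i^{-1}(x_0)$. The interval $h_i(I)$ contains $[x_0-y_1,x_0+y_1]$, where $y_1=e^{-L(s/2)}\le\frac12$.

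For $y_0<t<y_1$, the half-circle $\{z\in\HP:|z-x_0|=t\}$ projects to a crosscut of $\Omega_i$ with both ends on $\Gamma_i[I]$. Together with $\Gamma_i[I]$ this crosscut separates $v$ from $\infty$, so it meets $\sigma$. Therefore
\[
\WW(\sigma,\Ch\setminus\Gamma_i[I])\ge\frac1\pi\log\frac{y_1}{y_0}\ge\frac1\pi\big(d-L(s/2)\big).
\]
Comparing with \eqref{eq:upper}, and using $L(s/2)\le2E/s$, we get $d\lesssim E+\sqrt Y$. This holds for all $i$ and all $v\in V_i$, so
\[
Y\le C_0\big(E+\sqrt Y\big)
\]
for a constant $C_0$. Lemma~\ref{lem:energy} with $\eps=1/(2C_0)$ now gives $Y\lesssim\sqrt Y$. So $Y$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that no $\partial\De_i$ contains a singular value. By Proposition~\ref{prop:depth} and Lemma~\ref{lem:tracts}, $R(r)$ is bounded. So the disks $\De_i$ are bounded.

Let $\Omega_i^\infty$ be the component of $\Ch\setminus\ov{\De_i}$ containing $\infty$. By Carath\'eodory's kernel theorem, the normalized Riemann maps $(\D,0)\to(\Omega_i,\infty)$ converge locally uniformly to that of $\Omega_i^\infty$ as $r\to1$. Since $Y$ is bounded, the preimages of the points of $V_i$ stay in a compact subset of $\D$. Hence $V_i\subset\Omega_i^\infty$, and so $S_i\subset\Omega_i^\infty$.

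The full continuum $\Ch\setminus\Omega_i^\infty$ therefore has a simply connected neighbourhood $O\subset\C$ disjoint from $S_i$. The branch $\psi:O\to\C$ of Lemma~\ref{lem:branch} maps $\De_i$ onto $\De_{i-1}$, and hence $\ov{\De_i}$ onto $\ov{\De_{i-1}}$. Thus $\psi(O)$ is a neighbourhood of $\ov{\De_{i-1}}$ on which $f$ is univalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:herman}]
Numbers in $\HH$ are Brjuno numbers. If the boundary of the cycle contained no singular value, then by Theorem~\ref{thm:main} the disk $\De_0$ would be bounded and $f^p$ would be univalent near its closure. This contradicts Theorem~\ref{thm:H}.
\end{proof}

We finish with the application to the setting of \cite{BF17}.

\begin{proof}[Proof of Corollary~\ref{cor:FS}]
Let $v\in\partial\De_i$ be a singular value given by Theorem~\ref{thm:herman}, and let $P$ be a multiple of the period. Since $f(\partial\De_j)\subset\partial\De_{j+1}$, the orbit of $v$ stays on the boundary of the cycle. So it lies in the Julia set, and in the closures of the basic regions for $f^P$ which contain the disks. By hypothesis it avoids the boundaries of these regions.

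Given another cycle of Siegel disks, take $P$ divisible by both periods. By Theorem~\ref{thm:sep} the disks of the two cycles lie in different basic regions, so the orbit of $v$ does not meet the boundary of the second cycle. Finally, if the first cycle is bounded, then $v$ is a non-escaping point of the Julia set. This gives the count.
\end{proof}

\begin{thebibliography}{dFdM99}
\small

\bibitem[Ah73]{Ah73} L.~V. Ahlfors, \emph{Conformal invariants}, McGraw-Hill, 1973.

\bibitem[ABC04]{ABC04} A.~Avila, X.~Buff and A.~Ch\'eritat, \emph{Siegel disks with smooth boundaries}, Acta Math. \textbf{193} (2004), 1--30.

\bibitem[BF15]{BF15} A.~M. Benini and N.~Fagella, \emph{A separation theorem for entire transcendental maps}, Proc. London Math. Soc. \textbf{110} (2015), 291--324.

\bibitem[BF17]{BF17} A.~M. Benini and N.~Fagella, \emph{Singular values and non-repelling cycles for entire transcendental maps}, arXiv:1712.00273.

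\bibitem[BF18]{BF18} A.~M. Benini and N.~Fagella, \emph{Singular values and bounded Siegel disks}, Math. Proc. Cambridge Philos. Soc. \textbf{165} (2018), 249--265.

\bibitem[CE18]{CE18} A.~Ch\'eritat and A.~L. Epstein, \emph{Bounded type Siegel disks of finite type maps with few singular values}, Sci. China Math. \textbf{61} (2018).

\bibitem[CR16]{CR16} A.~Ch\'eritat and P.~Roesch, \emph{Herman's condition and Siegel disks of bi-critical polynomials}, Comm. Math. Phys. \textbf{344} (2016), 397--426.

\bibitem[dFdM99]{dFdM99} E.~de Faria and W.~de Melo, \emph{Rigidity of critical circle mappings I}, J. Eur. Math. Soc. \textbf{1} (1999), 339--392.

\bibitem[DPU26]{DPU26} K.~Drach, L.~Pardo-Sim\'on and B.~U\v{c}akar, \emph{Bounded-orbit wandering domains do not exist}, arXiv:2609.30103.

\bibitem[DLZ26]{DLZ26} D.~Dudko, Y.~Luo and R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

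\bibitem[DL22]{DL22} D.~Dudko and M.~Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[EL92]{EL92} A.~Eremenko and M.~Lyubich, \emph{Dynamical properties of some classes of entire functions}, Ann. Inst. Fourier \textbf{42} (1992), 989--1020.

\bibitem[GS03]{GS03} J.~Graczyk and G.~\'Swi\k{a}tek, \emph{Siegel disks with critical points in their boundaries}, Duke Math. J. \textbf{119} (2003), 189--196.

\bibitem[He85]{He85} M.~R. Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. \textbf{99} (1985), 593--612.

\bibitem[Po92]{Po92} Ch.~Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem[PRW26]{PRW26} N.~Prochorov, L.~Rempe and J.~Waterman, \emph{Absence of bounded-orbit wandering domains}, arXiv:2609.28279.

\bibitem[Re04]{Re04} L.~Rempe, \emph{On a question of Herman, Baker and Rippon concerning Siegel disks}, Bull. London Math. Soc. \textbf{36} (2004), 516--518.

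\bibitem[Re08]{Re08} L.~Rempe, \emph{Siegel disks and periodic rays of entire functions}, J. Reine Angew. Math. \textbf{624} (2008), 81--102.

\bibitem[Ro98]{Ro98} J.~T. Rogers, Jr., \emph{Diophantine conditions imply critical points on the boundaries of Siegel disks of polynomials}, Comm. Math. Phys. \textbf{195} (1998), 175--193.

\bibitem[RRRS]{RRRS} G.~Rottenfu{\ss}er, J.~R\"uckert, L.~Rempe and D.~Schleicher, \emph{Dynamic rays of bounded-type entire functions}, Ann. of Math. \textbf{173} (2011), 77--125.

\bibitem[Sw98]{Sw98} G.~\'Swi\k{a}tek, \emph{On critical circle homeomorphisms}, Bol. Soc. Brasil. Mat. \textbf{29} (1998), 329--351.

\bibitem[YZZ26]{YZZ26} F.~Yang, G.~Zhang and Y.~Zhang, \emph{A new premodel for bounded type Siegel disks of some transcendental entire functions}, arXiv:2611.22364.

\bibitem[Yo02]{Yo02} J.-C. Yoccoz, \emph{Analytic linearization of circle diffeomorphisms}, in: Dynamical systems and small divisors, Lecture Notes in Math. 1784, Springer, 2002, 125--173.

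\bibitem[Za10]{Za10} S.~Zakeri, \emph{On Siegel disks of a class of entire maps}, Duke Math. J. \textbf{152} (2010), 481--532.

\end{thebibliography}

\end{document}
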